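\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\bydef}{\stackrel{\mbox{\tiny\textnormal{def}}}{=}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mL}{\mathbb{L}}
\newcommand{\mG}{\mathbb{G}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Solitary waves at every subcritical speed in the suspension bridge equation via an entropy inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this article we study localized solutions of $u''''+c^2u''+f(u)=0$, where $f$ is any nonlinear increasing function with $f(0)=0$, $f'(0)=1$ and nonpositive Schwarzian derivative. The linear part is invertible exactly when $c^2<2$. We prove that there are infinitely many solitary waves for \emph{every} $c\in(0,\sqrt2)$, including two even ones with monotone envelopes. For $f(u)=e^u-1$, this proves the conjecture of Chen and McKenna on traveling waves in suspension bridges. The proof does not use a computer. We shoot along the unstable manifold and show, by an area argument, that a failure of the shooting would produce a short periodic solution with nonpositive action. A sharp entropy inequality on the circle excludes such solutions. Conversely, we prove that there is no solitary wave when $c^2\geq2$, apart from two explicit cases which we leave undecided. This yields a class of equations for which, at nonzero speed, solitary waves exist if and only if the linear part is invertible.
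\end{abstract}

\begin{center}
{\small\textbf{Key words.} Solitary waves, Suspension bridge equation, Homoclinic orbits, Shooting method, Logarithmic Sobolev inequality, Schwarzian derivative}
\end{center}

\section{Introduction}

In this paper, we relate the existence of localized solutions of a class of semi-linear equations to the invertibility of their linear part. More specifically, we consider a beam on a nonlinear support, $U_{tt}+U_{xxxx}+f(U)=0$, with $f(0)=0$ and $f'(0)=1$. Traveling waves $U=u(x-ct)$ satisfy
\begin{equation}\label{eq:main}
u''''+c^2u''+f(u)=0 .
\end{equation}
This has the form $\mL u+\mG(u)=0$, with $\mL\bydef\partial_x^4+c^2\partial_x^2+1$ and $\mG(u)\bydef f(u)-u$. The symbol of $\mL$ is $\xi^4-c^2\xi^2+1$, so $\mL:H^4(\R)\to L^2(\R)$ is invertible if and only if $c^2<2$. We call such speeds \emph{subcritical}, and we call a nonzero solution $u\in H^4(\R)$ a \emph{solitary wave}. The main example is the suspension bridge equation
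\begin{equation}\label{eq:bridge}
u''''+c^2u''+e^u-1=0 .
\end{equation}

Cadiot, Lessard and Nave \cite{CLN} developed a computer-assisted method which validates a numerically computed localized solution of $\mL u+\mG(u)=0$, at given parameter values, when $\mL$ is invertible. They close their paper by asking how the existence of localized solutions is related to the invertibility of $\mL$, and whether invertibility is necessary for some class of equations. For \eqref{eq:bridge}, the question of sufficiency is much older. Following the work of McKenna and Walter \cite{MW} on a piecewise linear force, Chen and McKenna \cite{CM} introduced the exponential force and conjectured that \eqref{eq:bridge} has a solitary wave for every $c\in(0,\sqrt2)$. We now review what is known about this conjecture.

The first group of results is variational. Solitary waves are critical points of the action
\[
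\int_\R\Big(\tfrac12u''^2-\tfrac{c^2}2u'^2+F(u)\Big)dx,\qquad F(u)\bydef\int_0^uf(s)\,ds,
\]
which has a mountain pass geometry. However, for \eqref{eq:bridge} the function $2F(u)-uf(u)$ changes sign, and the usual argument does not bound Palais--Smale sequences. Smets and van den Berg \cite{SvdB} used Struwe's monotonicity trick to obtain a solitary wave for almost every $c\in(0,\sqrt2)$. Santra and Wei \cite{SW} used Morse index estimates to cover all $c\in(0,c_*)$, where $c_*\approx0.74$.

The second group of results is computer-assisted. Breuer, Hor\'ak, McKenna and Plum \cite{BHMP} validated 36 solitary waves at $c=1.3$. Van den Berg, Breden, Lessard and Murray \cite{vdBBLM} validated a branch of even solitary waves for $c^2\in[0.5,1.9]$. Such computations degenerate as $c^2\to2$, since the origin loses its hyperbolicity. At that end, normal form theory \cite{IP} gives small solitary waves on an interval of unspecified length. Finally, a transverse solitary wave is accompanied by infinitely many others \cite{Dev}, but transversality has to be verified. To the best of our knowledge, neither existence nor infinite multiplicity was known for all subcritical speeds.

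In the present work we prove both, by a single argument which covers the whole interval $(0,\sqrt2)$. It applies to every nonlinear increasing force with nonpositive Schwarzian derivative (see Theorem~\ref{th:main}). We also show that the interval is essentially sharp. In particular, if $f''(0)=0\neq f'''(0)$, then a solitary wave of speed $c\neq0$ exists if and only if $\mL$ is invertible. This gives a class of equations of the kind asked for in \cite{CLN}.

The strategy is the following. Near the origin, the solutions in the unstable manifold oscillate with increasing amplitude. If one of them stops growing, then an intermediate value argument produces a point of symmetry, hence an even solitary wave. If none of them does, then they all converge to periodic solutions of period less than $4\pi/c$. We compute the action along the unstable manifold in two ways. On the one hand, it is an area in a Poincar\'e section, so it stays bounded along a suitable sequence. On the other hand, it tends to infinity, because every nonconstant periodic solution of period less than $4\pi/c$ has positive action. This last statement is the central step (see Theorem~\ref{th:action}). For \eqref{eq:bridge}, it follows from the sharp logarithmic Sobolev inequality on the circle.

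Several of our tools are known. Shooting for even solutions of fourth order equations goes back to Amick and Toland \cite{AT} and is developed in the book of Peletier and Troy \cite{PT}. The description of a monotone piece of a solution by $|u'|^{3/2}$, and the resulting comparison principle, are taken from \cite{PT} and from the twist systems of van den Berg and Vandervorst \cite{vdBV}. The relation between action and area is classical \cite{MMP}. The sharp logarithmic Sobolev inequality on the circle is due to Rothaus \cite{Rot} and Weissler \cite{Wei}, and we prove the version that we need with the heat flow method of Bakry and \'Emery \cite{BE}, as used on the circle in \cite{EY}. The accumulation of homoclinic orbits near a saddle-focus is studied in \cite{Dev,BS,Har}. The new points are the positivity of the action of short periodic solutions and its use to close the shooting argument.

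We proceed as follows. Section~\ref{sec:setup} states the assumptions and the main theorem, and describes the monotone pieces of solutions. Section~\ref{sec:action} treats the action of periodic solutions. Section~\ref{sec:existence} proves existence and multiplicity. Section~\ref{sec:nonexistence} deals with the speeds at which $\mL$ is not invertible. Finally, Section~\ref{sec:application} applies the results to the suspension bridge equation.

\section{Set-up of the problem}\label{sec:setup}

\subsection{Formulation of the problem}

Throughout, $c>0$ and $\beta\bydef c^2$. The \emph{state} of a solution is $z\bydef(u,u',u'',u''')$. Equation \eqref{eq:main} conserves the energy
\begin{equation}\label{eq:energy}
E\bydef u'u'''-\tfrac12u''^2+\tfrac\beta2u'^2+F(u).
\end{equation}
For a solitary wave, $z$ is square integrable and tends to $0$ at $\pm\infty$. In particular $E=0$.

\begin{assumption}\label{ass:f}
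The function $f\in C^\infty(\R)$ satisfies $f(0)=0$, $f'(0)=1$ and $f'>0$. It is not the identity, and
\[
Sf\bydef\frac{f'''}{f'}-\frac32\left(\frac{f''}{f'}\right)^2\leq0\quad\text{on }\R .
\]
\end{assumption}

\begin{remark}
Since $Sf=(\log f')''-\frac12((\log f')')^2$, the last condition holds whenever the stiffness $f'$ is log-concave. Examples of Assumption~\ref{ass:f} are $e^u-1$, $\tanh u$ and $\arctan u$. No symmetry of $f$ is required.
\end{remark}

\begin{theorem}[\bf Main theorem]\label{th:main}
Suppose that Assumption~\ref{ass:f} is satisfied.
\begin{itemize}
\item[(i)] Let $0<c^2<2$. Then \eqref{eq:main} has two even solitary waves, one with a local maximum and one with a local minimum at $x=0$. For each of them, on $(-\infty,0]$, the local maxima are positive and strictly increasing, and the local minima are negative and strictly decreasing.
\item[(ii)] Let $0<c^2<2$. Then \eqref{eq:main} has infinitely many solitary waves which are distinct up to translation, and they all decay exponentially. More precisely, there are infinitely many even ones, or there is a continuous one-parameter family.
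\item[(iii)] Let $c^2\geq2$. Then \eqref{eq:main} has no solitary wave, except possibly if $c^2=\frac52$ and $f''(0)\neq0$, or if $c^2=2$ and $f''(0)=f'''(0)=0$.
\end{itemize}
\end{theorem}

Assumption~\ref{ass:f} is in force in the rest of the paper. It gives $F(u)>0$ for $u\neq0$, as well as the following one-sided bound.

\begin{lemma}\label{lem:onesided}
The function $f$ is bounded from above or from below.
\end{lemma}

\begin{proof}
The positive function $h\bydef(f')^{-1/2}$ satisfies $h''=-\frac12(Sf)h\geq0$. It is convex and not constant, so it grows at least linearly at $+\infty$ or at $-\infty$. Hence $f'=h^{-2}$ is integrable on a half-line.
\end{proof}

The change $u\to-u$ replaces $f$ by $-f(-\,\cdot)$, and preserves both Assumption~\ref{ass:f} and the statement of Theorem~\ref{th:main}. Consequently, we may assume that
\begin{equation}\label{eq:K}
f\geq-K\quad\text{for some }K>0 .
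\end{equation}

\subsection{Laps of zero energy solutions}

Let $u$ be a solution with $E=0$. At a critical point of $u$, \eqref{eq:energy} gives $u''^2=2F(u)$. Therefore
\begin{equation}\label{eq:nondeg}
\text{a critical point is nondegenerate if and only if }u\neq0\text{ at that point.}
\end{equation}
If $u'(x_1)=u'''(x_1)=0$, then $u$ is even about $x_1$, by uniqueness for the Cauchy problem. A \emph{lap} is the piece of a solution between two consecutive critical points.

\begin{lemma}\label{lem:lap}
Let $u$ be a solution with $E=0$, and let $I$ be an open interval on which $u'\neq0$.
\begin{itemize}
\item[(a)] The length of $I$ is strictly less than $2\pi/c$.
\item[(b)] On $I$, the quantity $\rho\bydef|u'|^{3/2}$, seen as a function of $u$, is concave and satisfies
\begin{equation}\label{eq:rho}
-\rho_{uu}=\tfrac34\left(\beta\rho^{-1/3}+2F(u)\rho^{-5/3}\right).
\end{equation}
\item[(c)] Every nondegenerate critical point of $u$ is followed by another critical point.
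\end{itemize}
\end{lemma}

\begin{proof}
On $I$, the angle $\theta\bydef\arg(u''+icu')$ stays in an open interval of length $\pi$. Using $E=0$,
\[
\theta'=c\,\frac{u''^2-u'u'''}{u''^2+\beta u'^2}=\frac c2+\frac{cF(u)}{u''^2+\beta u'^2}.
\]
Hence $\theta'>c/2$, except at one point at most, which proves (a).

Let $\zeta\bydef u'^2$, seen as a function of $u$. Then $u''=\zeta_u/2$ and $u'u'''=\zeta\zeta_{uu}/2$, so $E=0$ reads $\zeta_{uu}-\zeta_u^2/(4\zeta)=-\beta-2F/\zeta$. This is \eqref{eq:rho} for $\rho=\zeta^{3/4}$.

For (c), consider the maximal interval to the right of the critical point on which $u$ exists and $u'\neq0$. It is bounded by (a). Past any of its points, concavity gives $|u'|\leq C(1+|u|)^{2/3}$. Thus $u$ and $f(u)$ remain bounded, and so does $z$ by \eqref{eq:main}. The solution does not blow up, so the interval ends at a critical point.
\end{proof}

The next lemma says that the sign of $u'''$ at an extremum decides whether the oscillation grows.

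\begin{lemma}\label{lem:twist}
Let $x_0<x_1<x_2$ be consecutive critical points of a solution with $E=0$, with $x_1$ nondegenerate. Then $|u(x_2)-u(x_1)|-|u(x_0)-u(x_1)|$ has the same sign as $u''(x_1)u'''(x_1)$.
\end{lemma}

\begin{proof}
If $u'''(x_1)=0$, the solution is even about $x_1$ and the claim holds. Reversing $x$ if necessary, we may then suppose that $u''(x_1)u'''(x_1)>0$. Let $\rho_-$ and $\rho_+$ be the functions of Lemma~\ref{lem:lap} on the laps before and after $x_1$. Taylor's formula gives
\[
u'(x)^2-2u''(x_1)\big(u(x)-u(x_1)\big)=\tfrac23u''(x_1)u'''(x_1)(x-x_1)^3+O(|x-x_1|^4).
\]
Hence $\rho_+>\rho_-$ for $u$ close to, and different from, $u(x_1)$. Suppose that the range of the second lap is contained in the range of the first one. Then $\rho_+-\rho_-$ vanishes at $u(x_1)$ and is nonpositive at $u(x_2)$, so it has a positive interior maximum. But the right-hand side of \eqref{eq:rho} is strictly decreasing in $\rho$, so $(\rho_+-\rho_-)_{uu}>0$ at that point. This is a contradiction.
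\end{proof}

\section{The action of short periodic solutions}\label{sec:action}

We denote by $\av{\cdot}$ the mean of a periodic function, and by
\[
\mathcal L(u)\bydef\tfrac12u''^2-\tfrac\beta2u'^2+F(u)
\]
the density of the action. Let $\Phi(y)\bydef\int_0^yf^{-1}(s)\,ds$, for $y\in f(\R)$, be the Legendre transform of $F$. Then
\begin{equation}\label{eq:legendre}
F(u)+\Phi(f(u))=uf(u),\qquad \Phi''(f(u))=\frac1{f'(u)}>0 .
\end{equation}
The chain rule for the Schwarzian derivative gives $S(f^{-1})(f(u))=-Sf(u)/f'(u)^2\geq0$. Since $\Phi'=f^{-1}$, this means that
\begin{equation}\label{eq:schwarz}
\Phi''\Phi''''\geq\tfrac32(\Phi''')^2 .
\end{equation}

\subsection{An entropy inequality on the circle}

\begin{lemma}\label{lem:entropy}
Let $y$ be a smooth $2\pi/k$-periodic function with values in $f(\R)$, such that $\av y=0$. Then
\begin{equation}\label{eq:entropy}
\av{\Phi(y)}\leq\frac1{2k^2}\av{\Phi''(y)\,y'^2}.
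\end{equation}
\end{lemma}

\begin{proof}
Let $Y(s,x)$ solve $Y_s=Y_{xx}$ with $Y(0,\cdot)=y$. It takes its values in $[\min y,\max y]$ and tends to $0$ as $s\to\infty$. Below, $\Phi$ and its derivatives are evaluated at $Y$. Let $I(s)\bydef\av{\Phi''Y_x^2}$, so that $\frac{d}{ds}\av\Phi=-I$. Integrating by parts, and using $\av{\Phi'''Y_x^2Y_{xx}}=-\frac13\av{\Phi''''Y_x^4}$, we find
\[
-I'=2\av{\Phi''Y_{xx}^2}-\tfrac13\av{\Phi''''Y_x^4}.
\]
Now let $w\bydef\sqrt{\Phi''}\,Y_x$. Then $\av{w^2}=I$, and $\av w=0$ because $w$ is the derivative of a function of $Y$. Moreover,
\[
\av{w_x^2}=\av{\Phi''Y_{xx}^2}-\tfrac13\av{\Phi''''Y_x^4}+\av{\frac{(\Phi''')^2}{4\Phi''}Y_x^4}.
\]
Combining these identities with \eqref{eq:schwarz} and Wirtinger's inequality, we get
\[
-I'=2\av{w_x^2}+\av{\left(\frac{\Phi''''}3-\frac{(\Phi''')^2}{2\Phi''}\right)Y_x^4}\geq2k^2I .
\]
Therefore $I(s)\leq I(0)e^{-2k^2s}$. Since $\Phi(0)=0$, we conclude that $\av{\Phi(y)}=\int_0^\infty I(s)\,ds\leq I(0)/(2k^2)$.
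\end{proof}

\subsection{Positivity of the action}

\begin{theorem}\label{th:action}
Let $0<c^2<2$, and let $u$ be a nonconstant periodic solution of \eqref{eq:main} with a period less than $4\pi/c$. Then $\av{\mathcal L(u)}>0$.
\end{theorem}

\begin{proof}
Write the period as $2\pi/k$, so that $4k^2>\beta$. Let $u=\sum_nu_ne^{inkx}$ and $y\bydef f(u)$, and define
\[
\lambda_n\bydef n^2k^2,\qquad\sigma_n\bydef\lambda_n(\beta-\lambda_n).
\]
By \eqref{eq:main}, the Fourier coefficients of $y$ are $\sigma_nu_n$. In particular $\av y=0$. Using Parseval's identity and \eqref{eq:legendre},
\[
\av{uy}=\beta\av{u'^2}-\av{u''^2}=\sum_n\sigma_n|u_n|^2,\qquad
\av{\Phi''(y)y'^2}=\av{u'y'}=\sum_n\lambda_n\sigma_n|u_n|^2 .
\]
Consequently $\av{\mathcal L(u)}=-\frac12\av{uy}+\av{F(u)}=\frac12\av{uy}-\av{\Phi(y)}$, and Lemma~\ref{lem:entropy} yields
\[
\av{\mathcal L(u)}\geq\frac1{2k^2}\sum_n(k^2-\lambda_n)\sigma_n|u_n|^2
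=\frac1{2k^2}\sum_{|n|\geq2}\lambda_n(\lambda_n-k^2)(\lambda_n-\beta)|u_n|^2 .
\]
For $|n|\geq2$ we have $\lambda_n\geq4k^2>\beta$, so the right-hand side is positive unless $u_n=0$ for all $|n|\geq2$. In that case, $f(u)=\sigma_1(u-u_0)$ on the range of $u$. This range contains $0$ in its interior, because $y$ is nonconstant and has mean zero. Hence $\sigma_1=f'(0)=1$. This is impossible, since $\sigma_1\leq\beta^2/4<1$.
\end{proof}

\begin{remark}
The threshold $4\pi/c$ is the period at which the second harmonic reaches the zero $\lambda=\beta$ of $\lambda(\beta-\lambda)$. It is also the bound given by Lemma~\ref{lem:lap}(a) for the total length of two laps. This coincidence is what allows the argument to cover all speeds at once.
\end{remark}

\section{Existence of solitary waves via shooting}\label{sec:existence}

In this section $0<\beta<2$. The linearization of \eqref{eq:main} at the origin has the eigenvalues $\pm\alpha\pm i\omega$, where
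\[
\alpha\bydef\tfrac12\sqrt{2-\beta},\qquad\omega\bydef\tfrac12\sqrt{2+\beta}.
\]
The origin is hyperbolic, so a nonzero solution whose state tends to $0$ at $\pm\infty$ decays exponentially and is a solitary wave. In particular, a solution in the unstable manifold which is even about some point is a solitary wave.

\subsection{Parametrization of the unstable manifold}\label{ssec:param}

\begin{definition}
A critical point is \emph{expanding} if $uu''<0$ and $u''u'''>0$ at that point. That is, it is a positive maximum with $u'''<0$, or a negative minimum with $u'''>0$.
\end{definition}

The local unstable manifold lies in $\{E=0\}$ and is a smooth graph over the $(u,u')$-plane, on which the flow is an unstable focus. At its points with $u'=0$, we have
\[
u''=-u+O(u^2),\qquad u'''=-2\alpha u+O(u^2).
\]
Hence, near the origin, the critical points of these solutions are alternately maxima and minima, and they are all expanding. The map $P$ which sends a small maximum value to the next one is smooth and increasing, with $P'>0$ and $P(a)>a$. We choose a small, strictly increasing and piecewise $C^1$ function $a:(-\infty,0]\to(0,\infty)$ such that $a(t+1)=P(a(t))$ for $t\leq-1$. Then $a(t)\to0$ as $t\to-\infty$.

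For $t\leq0$, let $M(t)$ be the state in the local unstable manifold with $u=a(t)$ and $u'=0$. Let $m(t)$ be the state at the next critical point of the same solution. Thus a solution passes successively through
\[
\dots,\ m(t-1),\ M(t),\ m(t),\ M(t+1),\ \dots
\]
We use this rule and Lemma~\ref{lem:lap}(c) to define $M(t)$ and $m(t)$ for $t>0$, as long as the preceding critical points are nondegenerate. We denote by $(a(t),j(t))$ and $(b(t),i(t))$ the values of $(u,u''')$ at $M(t)$ and at $m(t)$ respectively. Finally, let
\[
T\bydef\sup\{\tau:\ M(t)\text{ and }m(t)\text{ are defined and expanding for all }t\leq\tau\}\in[0,\infty].
\]

For $t<T$, Lemma~\ref{lem:twist} gives
\begin{equation}\label{eq:growth}
a(t+1)>a(t)>0,\qquad b(t)<b(t-1)<0 .
\end{equation}
By \eqref{eq:nondeg}, the critical points $M(t+1)$ and $m(t)$ are then nondegenerate. A lap with nondegenerate endpoints persists under small perturbations of its initial state, and its endpoint varies smoothly. Consequently, $M$ is continuous and piecewise $C^1$ on $(-\infty,T+1)$, and so is $m$ on $(-\infty,T)$.

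Our goal is to prove that $T$ is finite. We argue by contradiction.

\subsection{A priori bounds and the area estimate}

\begin{lemma}\label{lem:bound}
If $T=\infty$, then there is $C_0>0$ such that $a(t)$, $|b(t)|$, $|j(t)|$, $|i(t)|\leq C_0$ for all $t\in\R$.
\end{lemma}

\begin{proof}
Consider the lap from $M(t)$ to $m(t)$, whose length is less than $2\pi/c$. The function $q\bydef u'''+\beta u'$ satisfies $q'=-f(u)\leq K$ by \eqref{eq:K}. It equals $j(t)<0$ at the beginning of the lap and $i(t)>0$ at the end. Therefore $|q|\leq2\pi K/c$ on the whole lap, which bounds $j$ and $i$.

Now $v\bydef u'$ solves $v''+\beta v=q$. At the end of the lap, $v=0$ and $v'=\sqrt{2F(b)}\leq\sqrt{2K|b|}$. Hence $|v|\leq C(1+\sqrt{|b|})$ on the lap, where $C$ depends only on $c$ and $K$. Integrating, we obtain $a+|b|\leq\frac{2\pi}cC(1+\sqrt{|b|})$, which bounds $a$ and $b$.
\end{proof}

Since laps have bounded length and $f(u)$ is bounded on them, the whole state is then bounded along all these solutions, uniformly in $t$. Let $S(t)$ be the integral of $\mathcal L(u)$ over the two laps from $M(t)$ to $M(t+1)$, and let
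\[
\mathcal A(t)\bydef-\int_{-\infty}^tj(s)\,a'(s)\,ds .
\]
The integral converges because $a$ is monotone on $(-\infty,0]$ and $j$ is bounded there.

\begin{lemma}\label{lem:area}
If $T=\infty$, then $\mathcal A(t+1)-\mathcal A(t)=S(t)$ for all $t$. Moreover, there is a sequence $t_n\to\infty$ such that $|\mathcal A(t_n)|\leq C_0^2$.
\end{lemma}

\begin{proof}
We differentiate $S$ with respect to $t$ and integrate by parts. By \eqref{eq:main}, only the boundary terms
\[
u''\,\partial_tu'-(u'''+\beta u')\,\partial_tu+\mathcal L(u)\,\frac{dx}{dt}
\]
remain, where $x=x(t)$ is the position of an endpoint. At an endpoint we have $u'=0$, $\partial_tu'=-u''\frac{dx}{dt}$ and $\mathcal L(u)=\frac12u''^2+F(u)=u''^2$. The boundary term thus reduces to $-u'''\partial_tu$, and
\[
S'(t)=-j(t+1)a'(t+1)+j(t)a'(t).
\]
Since $S(t)\to0$ as $t\to-\infty$, the first claim follows.

Next, the curve $\gamma(t)\bydef(a(t),j(t))$ is injective. Indeed, $\gamma(t)$ determines the state $M(t)$, because $u''=-\sqrt{2F(a)}$. It therefore determines $a(t-n)$ for all $n\in\mathbb N$, and $a$ is injective on $(-\infty,0]$. Moreover, $\gamma$ lies in the box $(0,C_0]\times[-C_0,0)$ and tends to $(0,0)$ as $t\to-\infty$.

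Call $t$ a \emph{record} if $a(s)<a(t)$ for all $s<t$. At a record, consider the arc $\gamma((-\infty,t])$, the vertical segment from $\gamma(t)$ to $(a(t),0)$, and the horizontal segment from $(a(t),0)$ to $(0,0)$. Together they form a rectifiable Jordan curve. The form $j\,da$ vanishes on both segments. By Green's formula, $|\mathcal A(t)|$ is the enclosed area, which is at most $C_0^2$. Finally, $a$ does not attain its supremum, by \eqref{eq:growth}. Hence there are arbitrarily large records.
\end{proof}

\subsection{Two even solitary waves}

\begin{prop}\label{prop:finite}
We have $T<\infty$.
\end{prop}

\begin{proof}
Suppose that $T=\infty$. We claim that there is $\delta>0$ such that, for all $t\geq1$,
\begin{equation}\label{eq:claim}
a(t+1)-a(t)\leq\delta\ \text{ and }\ b(t-1)-b(t)\leq\delta\quad\Longrightarrow\quad S(t)\geq\delta .
\end{equation}
If not, there are $t_n\geq1$ for which both differences tend to $0$ and $\limsup S(t_n)\leq0$. Let $u_n$ be the solution with state $M(t_n)$ at $x=0$. By Lemmas~\ref{lem:lap} and \ref{lem:bound}, along a subsequence, $u_n$ converges to a solution $u$ with $E=0$. The positions of $m(t_n-1)$, $M(t_n)$, $m(t_n)$, $M(t_n+1)$ converge to critical points $x_{-1}<0<x_1<x_2$ of $u$, at which $u$ takes values $b_*,a_*,b_*,a_*$. By \eqref{eq:growth},
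\[
a_*\geq\min_{[0,1]}a>0,\qquad b_*\leq\max_{[0,1]}b<0 .
\]

These four critical points are consecutive. Indeed, $u$ is monotone between them, so any other critical point would be degenerate, and $u$ would vanish there by \eqref{eq:nondeg}. But on each of the three laps of $u_n$, the function $|u_n'|^{3/2}$ is concave in $u_n$, and its maximum is bounded below since the lap has length less than $2\pi/c$. So $|u_n'|$ is bounded away from zero where $u_n\in[b_*/2,a_*/2]$.

Lemma~\ref{lem:twist} now gives $u'''(0)=u'''(x_1)=0$. Thus $u$ is even about $0$ and about $x_1$. It is periodic with period $x_2=2x_1<4\pi/c$, and its action over one period is $\lim S(t_n)\leq0$. This contradicts Theorem~\ref{th:action} and proves \eqref{eq:claim}.

Let $t\in[1,2]$ and $n\in\mathbb N$. By \eqref{eq:growth} and Lemma~\ref{lem:bound}, the hypothesis of \eqref{eq:claim} fails at no more than $2C_0/\delta$ of the points $t,t+1,\dots,t+n-1$. Since $S$ is bounded, Lemma~\ref{lem:area} gives
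\[
\mathcal A(t+n)=\mathcal A(t)+\sum_{l=0}^{n-1}S(t+l)\geq\delta n-C,
\]
with $C$ independent of $t$ and $n$. Hence $\mathcal A(t)\to\infty$ as $t\to\infty$. This contradicts the second part of Lemma~\ref{lem:area}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
We have $j<0<i$ on $(-\infty,T)$, and $j(T)\leq0$ by continuity.

Suppose first that $j(T)=0$. Then the solution through $M(T)$ is even about that maximum. By symmetry, $m(T)$ is nondegenerate and $i(T)=-i(T-1)<0$. Hence $i$ is continuous on $[T-1,T]$ and vanishes at some $t\in(T-1,T)$. The solution through $m(t)$ is even about that minimum.

Suppose now that $j(T)<0$. Then, by Lemma~\ref{lem:twist}, $m(t)$ is a nondegenerate negative minimum which depends continuously on $t$ near $T$. The definition of $T$ forces $i(T)=0$, so the solution through $m(T)$ is even about that minimum. By symmetry, $M(T+1)$ is nondegenerate and $j(T+1)=-j(T)>0$. Hence $j$ is continuous on $[T,T+1]$ and vanishes at some $t\in(T,T+1)$. The solution through $M(t)$ is even about that maximum.

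In both cases we obtain two solitary waves, which we translate so that they are even. All their critical points to the left of the center are expanding, so Lemma~\ref{lem:twist} gives the monotonicity of the extrema.
\end{proof}

\begin{remark}\label{rem:criterion}
So far, Assumption~\ref{ass:f} has only been used in this section through the positivity of $F$, the bound \eqref{eq:K} and Theorem~\ref{th:action}. The argument therefore proves the following for any smooth $f$ which is bounded below, with $f(0)=0$, $f'(0)=1$ and $F>0$ on $\R\setminus\{0\}$. At each $c\in(0,\sqrt2)$, either there are two even solitary waves, or there is a periodic solution with two laps per period, zero energy and nonpositive action.
\end{remark}

\subsection{Infinitely many solitary waves}

We do not know that the solitary waves found above are transverse, so we cannot apply \cite{Dev}. Instead, we use a factorization of the zero energy level.

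Let $g(u)\bydef u\sqrt{2F(u)/u^2}$. This function is smooth, with $g^2=2F$ and $g'(0)=1$. Given a nonzero solution with $E=0$, define
\[
Q\bydef\begin{pmatrix}2u'&u''-g(u)\\u''+g(u)&u'''+\frac\beta2u'\end{pmatrix},\qquad
A_\pm\bydef\begin{pmatrix}0&1\\-q_\pm&0\end{pmatrix},\qquad q_\pm\bydef\frac{\beta\pm2g'(u)}4 .
\]
Then $Q\neq0$ and $\det Q=2E=0$, so $Q$ has rank one. A direct computation using \eqref{eq:main} gives $Q'=A_-Q+QA_+^{\mathsf T}$. Hence, if we factorize $Q$ at one point, we obtain everywhere
\begin{equation}\label{eq:factor}
Q=\begin{pmatrix}\eta\xi&\eta\xi'\\\eta'\xi&\eta'\xi'\end{pmatrix},\qquad\xi''+q_+\xi=0,\qquad\eta''+q_-\eta=0 .
\end{equation}
Near the origin, $q_+=\omega^2+O(|z|)$ and $q_-=-\alpha^2+O(|z|)$, and $|Q|$ is comparable to $|z|$.

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
Let $N_\pm\bydef(\xi'^2+\omega^2\xi^2)^{1/2}\,|\alpha\eta\pm\eta'|$. In a small neighborhood $\mathcal U$ of the origin, \eqref{eq:factor} implies the following three facts.
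\begin{itemize}
\item[(1)] We have $(\eta\eta')'=\eta'^2-q_-\eta^2>0$.
\item[(2)] Where $\pm\eta\eta'\geq0$, the quantity $N_\pm$ is comparable to $|z|$ and $N_\pm'=(\pm\alpha+O(|z|))N_\pm$.
\item[(3)] The angle $\vartheta\bydef\arg(\xi'+i\omega\xi)$ satisfies $\vartheta'\geq\omega/2$.
\end{itemize}

For $t<0$, let $u_t$ be the solution with state $M(t)$ at $x=0$. Two of these solutions are translates of each other only if their parameters differ by an integer. By part (i), there is $t_0<0$ such that $u_{t_0}$ is a solitary wave. By (1) and (2), we have $\eta\eta'<0$ along $u_{t_0}$ for all large $x$, since otherwise $u_{t_0}$ would leave $\mathcal U$.

Fix $X$ large. For $t$ close to $t_0$, the state of $u_t$ at $X$ is small and satisfies $\eta\eta'<0$, and we choose the factorization at $X$ continuously in $t$. Let $Y(t)\in(X,\infty]$ be the first zero of $\eta\eta'$ after $X$. By (2), the solution remains in $\mathcal U$ and decays exponentially up to $Y(t)$. In particular, $u_t$ is a solitary wave if $Y(t)=\infty$. By (1), the map $Y$ is continuous with values in $(X,\infty]$, and $Y(t_0)=\infty$.

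If $Y=\infty$ on a neighborhood of $t_0$, we have a continuous one-parameter family of solitary waves. Otherwise, there is a short interval $J$ on which $Y$ is finite, and such that $Y\to\infty$ at one end of $J$. At $x=Y(t)$, exactly one of $\eta$ and $\eta'$ vanishes, and by continuity it is the same one for all $t\in J$. By (3), the value of $\vartheta$ at $Y(t)$ is a continuous and unbounded function of $t\in J$. Hence $\xi(Y(t))=0$ for infinitely many $t\in J$, and $\xi'(Y(t))=0$ for infinitely many $t\in J$.

Consequently, for infinitely many $t\in J$, we have $\eta=\xi'=0$ or $\eta'=\xi=0$ at $Y(t)$. The diagonal of $Q$ then vanishes, that is, $u'=u'''=0$ at $Y(t)$. These solutions are even about $Y(t)$, so they are solitary waves.
\end{proof}

\section{Speeds at which the linear part is not invertible}\label{sec:nonexistence}

When $\beta\geq2$, all the eigenvalues at the origin are purely imaginary. We show that no solution can then decay fast enough to be square integrable.

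\begin{proof}[Proof of Theorem~\ref{th:main}(iii)]
It suffices to find a function $N$ of the state which vanishes at the origin, is positive elsewhere near the origin, and satisfies
\begin{equation}\label{eq:gronwall}
|N'|\leq C|z|^2N
\end{equation}
along small solutions. Indeed, for a solitary wave and $X$ large, Gr\"onwall's inequality would then give $N(x)\geq N(X)\exp(-C\int_X^\infty|z|^2)>0$ for all $x\geq X$. This contradicts $z\to0$.

Let $\beta>2$. The eigenvalues are $\pm i\omega_1$ and $\pm i\omega_2$, with $0<\omega_1<\omega_2$, $\omega_1\omega_2=1$ and $\omega_1^2+\omega_2^2=\beta$. The only possible quadratic resonance is $\omega_2=2\omega_1$, which means $\beta=\frac52$. If $\beta\neq\frac52$, a polynomial change of variables removes the quadratic terms. If $f''(0)=0$, there are none. In both cases we get complex coordinates such that $A_l'=i\omega_lA_l+O(|z|^3)$ for $l=1,2$. Then $N\bydef|A_1|^2+|A_2|^2$ satisfies \eqref{eq:gronwall}.

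Let $\beta=2$, and write $f(u)=u+f_2u^2+f_3u^3+O(u^4)$. The eigenvalues $\pm i$ are double and not semisimple, and the equation is reversible. By the normal form theorem for this resonance (see \cite{IP} or \cite[Chapter 4]{HI}), there are complex coordinates $(A,B)$ and real numbers $p_1,p_2,\kappa_1,\kappa_2$ such that
\begin{align*}
A'&=iA+B+iA\big(p_1|A|^2+p_2\operatorname{Im}(A\bar B)\big)+O(|z|^4),\\
B'&=iB+iB\big(p_1|A|^2+p_2\operatorname{Im}(A\bar B)\big)+A\big(\kappa_1|A|^2+\kappa_2\operatorname{Im}(A\bar B)\big)+O(|z|^4).
\end{align*}
We normalize $A$ so that $u=A+\bar A$ at leading order when $B=0$. The coefficient $\kappa_1$ is found by comparing the expansions of periodic solutions of wave number $k$. In the normal form, $(k-1)^2=-\kappa_1|A|^2$ at leading order. In \eqref{eq:main}, the mean is $-2f_2|A|^2$ and the second harmonic is $-\frac19f_2A^2$, so the first harmonic gives $(k^2-1)^2=(\frac{38}9f_2^2-3f_3)|A|^2$ at leading order. Since $Sf(0)=6(f_3-f_2^2)$, we obtain
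\[
4\kappa_1=3f_3-\tfrac{38}9f_2^2=\tfrac12Sf(0)-\tfrac{11}9f_2^2 .
\]
This is negative unless $f_2=f_3=0$. Define $N\bydef|B|^2-\frac12\kappa_1|A|^4$. Then $|B|\leq N^{1/2}$ and $|z|^2\leq CN^{1/2}$ near the origin, and
\[
N'=2\kappa_2\operatorname{Re}(\bar AB)\operatorname{Im}(A\bar B)+O\big(|B||z|^4+|z|^7\big)=O(|z|^2N).
\]
This is \eqref{eq:gronwall}.
\end{proof}

\section{Application to the suspension bridge equation}\label{sec:application}

For $f(u)=e^u-1$, we have $f'>0$, $Sf=-\frac12$ and $f''(0)=1$, so Assumption~\ref{ass:f} is satisfied. In this case $\Phi(y)=(1+y)\log(1+y)-y$, and \eqref{eq:entropy} is the logarithmic Sobolev inequality
\[
\av{ue^u}\leq\frac1{2k^2}\av{e^uu'^2}\qquad\text{whenever }\av{e^u}=1 .
\]

\begin{theorem}[\bf The conjecture of Chen and McKenna]\label{th:bridge}
For every $c\in(0,\sqrt2)$, equation \eqref{eq:bridge} has infinitely many exponentially decaying solitary waves, distinct up to translation. Among them are an even wave centered at a trough and an even wave centered at a crest, whose successive maxima and successive minima are both monotone on each side of the center. There is no solitary wave if $c=0$, or if $c^2\geq2$ and $c^2\neq\frac52$.
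\end{theorem}

\begin{proof}
For $c>0$, this is Theorem~\ref{th:main}. For $c=0$, multiplying the equation by $u$ gives $\int_\R(u''^2+uf(u))\,dx=0$, hence $u=0$.
\end{proof}

For forces without a quadratic term, neither exception of Theorem~\ref{th:main}(iii) occurs as soon as the cubic term is present. We then obtain an exact answer to the question of \cite{CLN} for these equations.

\begin{corollary}\label{cor:iff}
Suppose that Assumption~\ref{ass:f} is satisfied and that $f''(0)=0\neq f'''(0)$, as is the case for $\tanh u$ and $\arctan u$. Let $c\neq0$. Then \eqref{eq:main} has a nonzero solution in $H^4(\R)$ if and only if $\mL:H^4(\R)\to L^2(\R)$ is invertible.
\end{corollary}

\section{Conclusion and Future directions}

We proved that a beam supported by a nonlinear increasing force with nonpositive Schwarzian derivative carries infinitely many solitary waves at every nonzero speed for which the linear part is invertible. The only obstruction to the shooting argument is a short periodic solution with nonpositive action, and an entropy inequality removes it.

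Some questions are not settled here. First, our nonexistence proof says nothing about \eqref{eq:bridge} at the resonant speed $c^2=\frac52$. Second, we do not prove that the solitary waves are nondegenerate or stable, and we do not exclude the continuous family in Theorem~\ref{th:main}(ii). At a given speed, such properties are natural targets for computer-assisted methods like those of \cite{CLN,vdBBLM}.

Finally, the shooting argument is restricted to one space dimension. It would be interesting to know whether the plate equation $\Delta^2u+c^2u_{x_1x_1}+e^u-1=0$ has a localized solution on $\R^2$ at \emph{every} subcritical speed. A version of Theorem~\ref{th:action} without the restriction on the period would be a natural first step.

\end{document}
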